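\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathcal{GL}}
\newcommand{\CL}{\mathcal{CL}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\standing}[1]{\medskip\noindent\fbox{\parbox{.97\textwidth}{#1}}\medskip}

\title[Stability and instability of mapping class groups]{Stability and instability of mapping class groups acting on their boundaries}
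\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mapping class group of a surface has two standard boundaries: the space of complete geodesic laminations, and Thurston's sphere of projective measured laminations. We decide the question of topological stability for both. The action on the first is stable, as is the action on every closed invariant set of geodesic laminations. The proof shows that these actions are subshifts of finite type.

The action on Thurston's sphere is not stable. Each of its neighborhoods contains continuum many actions, none of which factors onto it or onto another of them. All of these bound equivariant compactifications of Teichm\"uller space by a closed ball.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\ge 2$. Its mapping class group $\Mod(S)$ is not hyperbolic, but it acts on two compact spaces that serve many of the purposes of a Gromov boundary. One is the sphere $\PML(S)$ of projective measured laminations, which compactifies Teichm\"uller space $\Teich(S)$. The other is Hamenst\"adt's \emph{Furstenberg boundary} $\CL(S)$, consisting of the maximal geodesic laminations that are Hausdorff limits of simple closed geodesics \cite{Ham}. It is a closed invariant subset of the space $\GL(S)$ of all nonempty compact geodesic laminations, with the Hausdorff topology.

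We study how these actions respond to perturbation. Given two actions $\rho,\rho'$ of a group $\Gamma$ on a compact metric space $X$, we call $\rho$ an \emph{extension} of $\rho'$ if some continuous surjection $h\colon X\to X$ satisfies $h\circ\rho(\gamma)=\rho'(\gamma)\circ h$ for all $\gamma$. Such an $h$ is a \emph{semi-conjugacy}. An action is \emph{topologically stable} if its extensions form a neighborhood of it in $\Hom(\Gamma,\Homeo(X))$. Mann, Manning and Weisman \cite{MMW} proved that every hyperbolic group acts stably on its Gromov boundary. Our first result is the corresponding theorem for mapping class groups.

\begin{theorem}[Spaces of geodesic laminations are stable]\label{thm:main}
Let $\Gamma$ be a finite index subgroup of $\Mod(S)$, and let $X$ be a nonempty closed $\Gamma$--invariant subset of $\GL(S)$, for instance $\CL(S)$ or $\GL(S)$. For each $\epsilon>0$, the standard action has a neighborhood in $\Hom(\Gamma,\Homeo(X))$ all of whose elements are extensions of it, by semi-conjugacies that move no point further than $\epsilon$.
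\end{theorem}

The proof also shows that these actions are determined by finitely many local rules.

\begin{corollary}\label{cor:sft}
The space $\GL(S)$ has only finitely many closed $\Gamma$--invariant subsets. The action on each nonempty one is conjugate to a subshift of finite type over $\Gamma$.
\end{corollary}

One might expect the same stability on Thurston's sphere. It fails for every $S$, even with no requirement that the semi-conjugacy be close to the identity.

\begin{theorem}[The Thurston boundary is unstable]\label{thm:unstable}
Every neighborhood of the standard action in $\Hom(\Mod(S),\Homeo(\PML(S)))$ contains a Cantor set $\mc K$ of minimal actions with the following properties.
\begin{enumerate}
\item No element of $\mc K$ is an extension of the standard action, or of another element of $\mc K$. This remains true after restriction to any finite index subgroup.
\item Each element of $\mc K$ extends to an action on a closed ball whose restriction to the interior is conjugate to the action on $\Teich(S)$.
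\end{enumerate}
\end{theorem}

So Thurston's compactification is a limit of equivariant ball compactifications of Teichm\"uller space that are inequivalent to it and to each other.

Stability of boundary actions goes back to Sullivan \cite{Sul}, whose theorem on $C^1$ perturbations was generalized in \cite{KKL}. For $C^0$ perturbations, stability is known for hyperbolic groups \cite{BM,MM,MMW}, for uniform lattices acting on flag manifolds \cite{CINS}, for uniform lattices of Euclidean buildings \cite{NW}, and for meandering-hyperbolic actions \cite{Kim}. There is a relative version for relatively hyperbolic groups \cite{MMWrel}. Mann and Wolff \cite{MW} proved rigidity for the mapping class group of a once-marked surface acting on the circle. To our knowledge, stability had not been decided for either $\CL(S)$ or $\PML(S)$.

The closest precedent for the contrast between our two theorems is due to Connell, Islam, Nguyen and Spatzier \cite{CINS}. They show that a higher rank uniform lattice acts stably on the Furstenberg boundary, and unstably on the visual boundary, where one can push points equivariantly along Weyl chambers. In $\PML(S)$ the chambers are replaced by simplices of transverse measures. These do not vary continuously, and rescaling the weights of closed leaves is a discontinuous operation. We approximate it by homeomorphisms that almost commute with $\Mod(S)$, and then take limits of conjugates, in the spirit of Anosov and Katok \cite{AK}.

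The proof in \cite{MMW} rests on the fact that two codings of one boundary point stay uniformly close in the group. We replace this with a \emph{confluence} property: two short unzippings of a train track along a lamination have a common short unzipping. This is a local statement, so it survives perturbation, and the Church--Rosser argument from rewriting theory \cite{New} makes it global. Common splittings of train tracks are a classical tool \cite{PH,Mos}, and commuting splits underlie the flat cones of \cite{Ham}. Our use of zippers follows Zhu and Bonahon \cite{ZB}. The last step, from shadowing to stability, is Walters' argument \cite{Wal}. It was adapted to group actions in \cite{CL}, and applied to hyperbolic groups by Doucha \cite{Dou}.

\subsection{Necessity of semi-conjugacy}
Theorem~\ref{thm:main} is false with conjugacy in place of semi-conjugacy.

\begin{example}
Let $X\subset\GL(S)$ be a minimal closed invariant set. It is infinite and totally disconnected, hence a Cantor set. Partition $X$ into small clopen sets $X_i$, and choose homeomorphisms $X_i\times\{0,1\}\to X_i$. Together these carry the action on $X\times\{0,1\}$ to an action on $X$. The new action is close to the standard one, but it is not minimal.
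\end{example}

\subsection{Dehn filling}
For the once-punctured torus, instability of the Thurston boundary has a different and elementary source. One can deform $\mathrm{PSL}(2,\mathbb Z)$ in $\mathrm{PSL}(2,\mathbb R)$ so that Dehn twists become elliptic of finite order; compare the examples in \cite{MMWrel}. We do not know whether a small perturbation of the action on $\PML(S)$ can give Dehn twists finite order when $3g-3+p\ge2$. On $\CL(S)$, Theorem~\ref{thm:main} rules this out.

\subsection*{Outline}
Section~\ref{sec:setup} organizes the train tracks on $S$ into a directed graph. Section~\ref{sec:properties} shows that the tracks carrying a given lamination form a connected, confluent subgraph. Theorem~\ref{thm:main} and Corollary~\ref{cor:sft} are deduced in Section~\ref{sec:proof}. Section~\ref{sec:thurston}, which can be read on its own, proves Theorem~\ref{thm:unstable}.

\section{Set-up: coding laminations by train tracks}\label{sec:setup}

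We take the basic theory of laminations and train tracks as known; see \cite{PH} or \cite[\S2]{Ham}. Fix a complete hyperbolic metric of finite area on $S$. The space $\GL(S)$ is compact and metrizable, and Hausdorff convergence of laminations implies convergence of their tangent lines.

\begin{definition}[Tracks]
A \emph{track} is the tie neighborhood $N\subset S$ of a generic train track. Thus $N$ is a compact subsurface with corners, smoothly foliated by arcs called \emph{ties}. It is made of finitely many \emph{branches}, which are rectangles or annuli. Its boundary is transverse to the ties except along finitely many arcs, the \emph{cusps}. Each cusp lies in the interior of a tie, and no tie contains two cusps. Each complementary region has negative \emph{index}, meaning Euler characteristic minus half the number of cusps.

A \emph{route} is a bi-infinite path in $N$ transverse to the ties, recorded by the sequence of branches it traverses. A lamination $\lambda$ is \emph{in position} in $N$ if it lies in the interior of $N$, is transverse to the ties, and meets every tie. We write $U(N)$ for the set of $\lambda\in\GL(S)$ that are in position in some track isotopic to $N$.
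\end{definition}

We use the following standard facts.

\begin{proposition}\label{prop:standard}
Let $N$ be a track and let $\lambda\in\GL(S)$.
\begin{enumerate}
\item\label{itm:qg} The lifts to $\mathbb H^2$ of routes of $N$ are uniform quasi-geodesics. Distinct lifted routes have distinct pairs of endpoints.
\item\label{itm:carry} We have $\lambda\in U(N)$ if and only if every lifted leaf of $\lambda$ has the same endpoints as a lifted route, and these routes together traverse all branches of $N$.
\item\label{itm:thin} Let $E$ be a smooth line field defined near $\lambda$ and transverse to it. Every neighborhood of $\lambda$ contains a track, with ties tangent to $E$, in which $\lambda$ is in position.
\end{enumerate}
\end{proposition}

For \eqref{itm:qg} and \eqref{itm:carry}, see \cite[Theorems 1.5.4 and 1.6.6]{PH} and \cite[\S3.3]{Mos}. Item \eqref{itm:thin} is the usual construction of a track from a lamination; compare \cite[Theorem 1.6.5]{PH}. In each complementary region of $\lambda$, cut off the spikes far out along integral arcs of $E$, shrink what remains slightly, and delete it from $S$.

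The statements in \cite{PH} assume transverse recurrence. The reader may impose that condition on all tracks below. It holds for thin enough neighborhoods of a lamination and passes to carried tracks, and these are the only tracks we construct.

By \eqref{itm:qg} and \eqref{itm:carry}, the routes taken by $\lambda\in U(N)$ do not depend on how $\lambda$ is put in position. Also $U(\gamma N)=\gamma U(N)$ for $\gamma\in\Mod(S)$.

\begin{lemma}\label{lem:finite}
Each set $U(N)$ is open and closed in $\GL(S)$. There are finitely many $\Mod(S)$--orbits of isotopy classes of tracks, and each class has finitely generated stabilizer.
\end{lemma}

\begin{proof}
Being in position in $N$ is an open condition, since tangent lines of laminations vary continuously. Suppose that $\lambda_j\to\lambda$ with $\lambda_j\in U(N)$. The lifted routes meeting a given compact set form a compact space, on which the endpoints vary continuously. So each leaf of $\lambda$ corresponds to a limit of routes of the $\lambda_j$. Each branch is traversed by such a limit, whose geodesic is a leaf of $\lambda$. Hence $\lambda\in U(N)$.

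The indices of the complementary regions sum to $\chi(S)$. This bounds the number of branches, so there are finitely many tracks up to homeomorphism of $S$. Finally, the mapping classes supported in the closure of $S-N$ form a finitely generated group. This group has finite index in the stabilizer of $N$, because it contains every element of the stabilizer that fixes each branch and each side of each branch.
\end{proof}

\begin{definition}[Unzipping]\label{def:unzip}
A \emph{zipper} in $N$ is an embedded arc, possibly constant, that starts at a cusp and runs into the interior of $N$ transversely to the ties. Choose one zipper at each cusp. We require these to be disjoint, except that two may \emph{collide}, meeting at their tips to form a single arc transverse to the ties. Delete a thin strip along each zipper. If no tie of the resulting surface $N'$ contains two cusps, we call $N'$ an \emph{unzipping} of $N$. The unzipping is \emph{short} if no zipper meets any tie of $N$ twice.
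\end{definition}

An unzipping is a track, since indices add when complementary regions are joined. It satisfies $U(N')\subset U(N)$. The zippers of a short unzipping traverse boundedly many branches, so $N$ has only finitely many short unzippings up to isotopy.

\begin{definition}[The graph of tracks]
The directed graph $\mc T$ has a vertex for each isotopy class of tracks $N$ with $U(N)\neq\emptyset$. It has an arrow $N\to N'$ whenever $N'$ is isotopic to a short unzipping of $N$. For $\lambda\in\GL(S)$, let $\mc T(\lambda)$ be the subgraph spanned by the vertices $N$ with $\lambda\in U(N)$.
\end{definition}

The group $\Mod(S)$ acts on $\mc T$, and $\mc T(\gamma\lambda)=\gamma\mc T(\lambda)$. We regard $\mc T(\lambda)$ as the code of $\lambda$. It is nonempty by Proposition~\ref{prop:standard}\eqref{itm:thin}.

\section{Properties of the graphs $\mc T(\lambda)$}\label{sec:properties}

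\subsection{Unzipping along a lamination}
Let $\lambda$ be in position in $N$. Consider the open intervals of ties that miss $\lambda$ and have both endpoints on $\lambda$. Following such an interval along the two leaves through its endpoints sweeps out a strip, which we call a \emph{gap}. A gap ends exactly when it runs into a cusp, where the two leaves part.

No gap is bi-infinite or closed up, since two distinct lifted leaves would then have the same route. Each cusp is the end of a gap, since the branches on both sides of it meet $\lambda$. So every gap is either a half-infinite strip starting at a cusp, or a finite strip joining two cusps.

An unzipping of $N$ is \emph{along $\lambda$} if its zippers run along initial segments of gaps. Here the two zippers in a finite gap must either collide or occupy disjoint segments of that gap.

\begin{lemma}\label{lem:along}
Let $\lambda$ be in position in $N$.
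\begin{enumerate}
\item\label{itm:path} Every unzipping of $N$ along $\lambda$ is the end of a directed path in $\mc T(\lambda)$ starting at $N$.
\item\label{itm:redraw} Every unzipping $N'$ of $N$ with $\lambda\in U(N')$ is isotopic to an unzipping along $\lambda$ whose zippers cross the same ties.
\end{enumerate}
\end{lemma}

\begin{proof}
After an unzipping along $\lambda$, every tie still meets $\lambda$, so $\lambda$ is still in position. For \eqref{itm:path}, delete the zippers in small stages, stopping each time with the cusps on distinct ties.

For \eqref{itm:redraw}, isotope the pair $N'\subset N$ so that $\lambda$ is in position in $N'$. This gives a second position of $\lambda$ in $N$. In that position the zippers miss $\lambda$, so each runs in the gap of its cusp. Two of them cannot pass side by side in a gap, since some tie of $N'$ would then miss $\lambda$. Now the branches followed by each gap, the cusps at which it ends, and the order in which the gaps cross a tie are all determined by the routes of $\lambda$. These routes are the same in both positions. So the zippers can be redrawn in the original position, crossing the same ties in the same order.
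\end{proof}

The next lemma is essentially contained in \cite{ZB}.

\begin{lemma}\label{lem:basis}
The sets $U(N)$ form a basis for the topology of $\GL(S)$.
\end{lemma}

\begin{proof}
Put $\lambda$ in position in a track $N$. Let $N_r$ be an unzipping along $\lambda$ in which each zipper traverses at least $r$ branches, unless its whole gap is deleted.

Two routes of $N_r$ through a common tie of $N_r$ follow the same branches of $N$ for $r-1$ steps in each direction. Indeed, if they parted sooner at a cusp of $N$, the strip deleted from that cusp would run back between them and separate them on the given tie.

Let $\mu\in U(N_r)$. Both $\lambda$ and $\mu$ cross every tie of $N_r$, so they traverse the same paths of length $r-1$ in $N$. By Proposition~\ref{prop:standard}\eqref{itm:qg}, each leaf segment of one stays a bounded distance from a leaf segment of the other, for a length that tends to infinity with $r$. Hence the Hausdorff distance from $\mu$ to $\lambda$ tends to $0$ as $r\to\infty$, uniformly in $\mu\in U(N_r)$.
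\end{proof}

\subsection{Confluence}
Shortness was defined with the following lemma in mind. Its point is that the two new arrows are single arrows, and not longer paths.

\begin{lemma}[Diamond property]\label{lem:diamond}
If $N\to N_1$ and $N\to N_2$ are arrows of $\mc T(\lambda)$, then there are arrows $N_1\to N'$ and $N_2\to N'$ of $\mc T(\lambda)$ with a common end $N'$.
\end{lemma}

\begin{proof}
Put $\lambda$ in position in $N$. By Lemma~\ref{lem:along}\eqref{itm:redraw}, we may take $N_1$ and $N_2$ to be short unzippings along $\lambda$. Shorten the nonconstant, noncolliding zippers slightly, so that their tips lie on distinct ties of $N$ and on no tie through a cusp of $N$. This does not change the isotopy classes of $N_1$ and $N_2$.

Let $N'$ be obtained by deleting every segment of a gap that is deleted in $N_1$ or in $N_2$. This is an unzipping along $\lambda$, so $N'\in\mc T(\lambda)$.

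Consider what must be deleted from $N_1$ to obtain $N'$. In each gap of $N_1$, it is a union of segments starting at the ends of that gap, and it is covered by the zippers of $N_2$. If the whole of a finite gap of $N_1$ is to be deleted, it is covered by at most two of those zippers, coming from opposite ends. We divide it accordingly into two colliding zippers, one of which may be constant. So $N'$ is an unzipping of $N_1$ in which every zipper is a subarc of a zipper of $N_2$. Such an arc meets no tie of $N$ twice, and each tie of $N_1$ is contained in a tie of $N$. Hence $N_1\to N'$. By symmetry $N_2\to N'$.
\end{proof}

\subsection{Connectedness}
We call a directed graph \emph{connected} if its underlying undirected graph is.

\begin{lemma}\label{lem:connected}
For every $\lambda\in\GL(S)$, the graph $\mc T(\lambda)$ is connected.
\end{lemma}

\begin{proof}
Let $E$ be a smooth line field transverse to $\lambda$, defined on a neighborhood of $\lambda$. An \emph{$E$--track} is a track with ties tangent to $E$ in which $\lambda$ is in position.

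We first show that all $E$--tracks lie in one component of $\mc T(\lambda)$. Any two contain a third in their interiors, by Proposition~\ref{prop:standard}\eqref{itm:thin}. So consider $E$--tracks $N'\subset N$. In a gap of $N$, look at the tie intervals that are not contained in $N'$. They fill a bounded part of the gap, since $\partial N'$ is compact. A component of this part that did not start at a cusp of $N$ would give a bigon in $S-N'$, which has index zero. So this part consists of initial segments of the gap. The rest of $N-N'$ is a collar of $\partial N$, which can be removed by an isotopy along the ties. Thus $N'$ is isotopic to an unzipping of $N$ along $\lambda$, and Lemma~\ref{lem:along}\eqref{itm:path} applies. Write $C(E)$ for the component containing the $E$--tracks. It depends only on the germ of $E$ along $\lambda$.

Every vertex of $\mc T(\lambda)$ is an $E$--track for some $E$. It remains to show that $C(E_0)=C(E_1)$ for any two such line fields. At each point of $\lambda$ there is a unique angle $\theta\in(-\pi,\pi)$ through which $E_0$ can be rotated to $E_1$ without passing the tangent line of $\lambda$. The function $\theta$ is a continuous lift, over $\lambda$, of the smooth $\mathbb R/\pi\mathbb Z$--valued angle from $E_0$ to $E_1$. It therefore extends to a smooth lift near $\lambda$. Rotating $E_0$ by $t\theta$ gives a smooth family $E_t$, $t\in[0,1]$, of line fields transverse to $\lambda$.

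Let $N$ be an $E_t$--track and let $t'$ be close to $t$. Away from the cusps, $\partial N$ is still transverse to $E_{t'}$. Replacing each cusp by a nearby integral arc of $E_{t'}$ gives an $E_{t'}$--track. It is isotopic to $N$, because the ties of $N$ are compact arcs and its cusps lie on distinct ties. So $C(E_t)$ is locally constant in $t$, and hence constant.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:sft}}\label{sec:proof}

The surface plays no further part in the proof of Theorem~\ref{thm:main}. We use only Lemmas~\ref{lem:finite}, \ref{lem:basis}, \ref{lem:diamond} and~\ref{lem:connected}, and the facts that each vertex of $\mc T$ has finitely many outgoing arrows and that $N\to N'$ implies $U(N')\subset U(N)$.

\standing{In this section we fix $\Gamma$ and $X$ as in Theorem~\ref{thm:main}, a metric $d$ on $X$, and a finite symmetric generating set $\Sigma$ of $\Gamma$. We write $U(N)$ for $U(N)\cap X$, and discard from $\mc T$ the vertices for which this set is empty. This does not change $\mc T(x)$ for $x\in X$.}

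Choose representatives $R_1,\dots,R_r$ for the $\Gamma$--orbits of vertices of $\mc T$. Their stabilizers in $\Gamma$ are finitely generated, since $\Gamma$ has finite index. Choose $\epsilon_0>0$ so that any two points at distance at most $\epsilon_0$ lie in exactly the same sets $U(R_i)$.

\begin{lemma}[Expansivity]\label{lem:expansive}
If $d(\gamma x,\gamma y)\le\epsilon_0$ for all $\gamma\in\Gamma$, then $x=y$.
\end{lemma}

\begin{proof}
The points $x$ and $y$ lie in the same sets $U(\gamma^{-1}R_i)$, and these sets form a basis.
\end{proof}

\begin{definition}
A \emph{$\delta$--pseudo-orbit} is a map $\xi\colon\Gamma\to X$ such that $d(\xi(s\gamma),s\xi(\gamma))<\delta$ for all $s\in\Sigma$ and $\gamma\in\Gamma$. Its \emph{code} is the subgraph $\mc T(\xi)$ of $\mc T$ spanned by
\[
\{\gamma^{-1}R_i \mid \gamma\in\Gamma,\ 1\le i\le r,\ \xi(\gamma)\in U(R_i)\}.
\]
\end{definition}

The code of a pseudo-orbit looks locally like the code of a point.

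\begin{lemma}\label{lem:local}
Let $\mc B$ be a finite set of vertices of $\mc T$. If $\delta$ is small enough, then for every $\delta$--pseudo-orbit $\xi$, every $\gamma\in\Gamma$ and every $N\in\mc B$,
\begin{equation}\label{eq:local}
\gamma^{-1}N\in\mc T(\xi)\iff N\in\mc T(\xi(\gamma)).
\end{equation}
\end{lemma}

\begin{proof}
Fix $f\in\Gamma$ and a vertex $N$. As $\delta\to0$, the distance from $\xi(f\gamma)$ to $f\xi(\gamma)$ tends to $0$, uniformly in $\xi$ and $\gamma$. Since $U(fN)$ is open and closed, for small $\delta$ we have
\begin{equation}\label{eq:transport}
\xi(\gamma)\in U(N)\iff\xi(f\gamma)\in U(fN)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
We impose \eqref{eq:transport} for finitely many pairs $(f,N)$.

First impose it with $N=R_i$, for $f$ in a finite symmetric generating set of the stabilizer of $R_i$. By induction it then holds for every $f$ in that stabilizer. So whether $\xi(\gamma)\in U(R_i)$ depends only on the vertex $\gamma^{-1}R_i$. This proves \eqref{eq:local} for $N=R_i$.

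Next, for each $N\in\mc B$, impose it for one $f$ such that $fN$ is some $R_i$. Then $\gamma^{-1}N=(f\gamma)^{-1}R_i$ lies in $\mc T(\xi)$ if and only if $\xi(f\gamma)\in U(R_i)$. By \eqref{eq:transport}, this is equivalent to $\xi(\gamma)\in U(N)$.
\end{proof}

\begin{proposition}[Shadowing]\label{prop:shadow}
For every $\epsilon>0$ there is $\delta>0$ with the following property. For each $\delta$--pseudo-orbit $\xi$, some $x\in X$ satisfies $d(\gamma x,\xi(\gamma))\le\epsilon$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basis}, there is a finite set $\mc A_0$ of vertices whose sets $U(N)$ cover $X$ and have diameter at most $\epsilon$. Put $\mc A=\mc A_0\cup\{R_1,\dots,R_r\}$ and $\mc A'=\mc A\cup\Sigma\mc A$. We choose a finite set $\mc B\supset\mc A'$ of vertices such that:
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\mc B$ contains the end of each directed path of length at most two starting at some $R_i$;
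\item\label{B2} for every $y\in X$, any two vertices of $\mc T(y)\cap\mc A'$ are joined by an undirected path in $\mc T(y)\cap\mc B$.
\end{enumerate}
To arrange \ref{B2}, note that by Lemma~\ref{lem:connected} the set $\mc T(y)\cap\mc A'$ lies in a finite connected subgraph of $\mc T(y)$. The same subgraph works for all points near $y$, since the sets $U(N)$ are open and closed. By compactness, finitely many such subgraphs suffice.

Take $\delta$ from Lemma~\ref{lem:local} for this $\mc B$, and let $\xi$ be a $\delta$--pseudo-orbit.

\smallskip
\emph{The graph $\mc T(\xi)$ is connected.} Let $C_\gamma=\mc T(\xi)\cap\gamma^{-1}\mc A$. These sets cover the vertices of $\mc T(\xi)$, since $\mc A$ contains the $R_i$. Each is nonempty, by \eqref{eq:local} and the choice of $\mc A_0$. For $s\in\Sigma$, the union $C_\gamma\cup C_{s\gamma}$ lies in $\gamma^{-1}\mc A'$. Applying \ref{B2} with $y=\xi(\gamma)$, and then \eqref{eq:local}, shows that this union lies in one component of $\mc T(\xi)$. Since $\Sigma$ generates $\Gamma$, there is only one component.

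\smallskip
\emph{The graph $\mc T(\xi)$ has the diamond property.} Let $N\to N_1$ and $N\to N_2$ be arrows of $\mc T(\xi)$, and write $N=\gamma^{-1}R_i$. By \ref{B1} and \eqref{eq:local}, the vertices $R_i$, $\gamma N_1$ and $\gamma N_2$ lie in $\mc T(\xi(\gamma))$. Lemma~\ref{lem:diamond} gives $N'\in\mc T(\xi(\gamma))$ with $\gamma N_1\to N'$ and $\gamma N_2\to N'$. Then $N'\in\mc B$ by \ref{B1}, so $\gamma^{-1}N'$ lies in $\mc T(\xi)$. It receives arrows from both $N_1$ and $N_2$.

\smallskip
Say that $N'$ is a \emph{descendant} of $N$ if a directed path in $\mc T(\xi)$, possibly of length zero, leads from $N$ to $N'$. Two directed paths with the same start can be completed to a rectangular grid of diamonds, so their ends have a common descendant. It follows that having a common descendant is an equivalence relation on the vertices of $\mc T(\xi)$. Adjacent vertices are equivalent, so by connectedness all vertices are. By induction, every finite set of vertices has a common descendant $N'$.

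The nonempty set $U(N')$ is contained in $U(N)$ for each $N$ in that finite set. By compactness, there is a point
\[
x\in\bigcap_{N\in\mc T(\xi)}U(N).
\]
Given $\gamma\in\Gamma$, choose $N\in\mc A_0$ with $\xi(\gamma)\in U(N)$. Then $\gamma^{-1}N\in\mc T(\xi)$, so $\gamma x\in U(N)$ too. Hence $d(\gamma x,\xi(\gamma))\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon\le\epsilon_0/2$. Take $\delta$ from Proposition~\ref{prop:shadow}. Let $\rho$ be an action with $d(\rho(s)z,sz)<\delta$ for all $s\in\Sigma$ and $z\in X$. Such actions form a neighborhood of the standard one.

For each $z\in X$, the map $\gamma\mapsto\rho(\gamma)z$ is a $\delta$--pseudo-orbit. So there is a point $h(z)$, unique by Lemma~\ref{lem:expansive}, such that
\begin{equation}\label{eq:h}
d(\gamma h(z),\rho(\gamma)z)\le\epsilon\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
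Uniqueness gives $h(\rho(\gamma)z)=\gamma h(z)$. Condition \eqref{eq:h} shows that $h$ has closed graph, so $h$ is continuous. Taking $\gamma$ to be the identity gives $d(h(z),z)\le\epsilon$.

In particular $h$ maps each of the nonempty sets $U(R_i)$ into itself. The image of $h$ is invariant, so it meets every set $U(N)$. It is therefore dense, and being compact it is all of $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sft}]
By Lemma~\ref{lem:basis}, a closed invariant subset of $\GL(S)$ is determined by the orbits of tracks $N$ for which it misses $U(N)$. There are only finitely many orbits, which proves the first claim.

For the second, record for each $x\in X$ and $\gamma\in\Gamma$ the set $\{i\mid\gamma x\in U(R_i)\}$. This map is continuous and injective, so it identifies $X$ with a subshift over $\Gamma$ on a finite alphabet. A subshift over a finitely generated group is of finite type if and only if it has the shadowing property \cite{CL}. Proposition~\ref{prop:shadow} is that property.
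\end{proof}

\section{Instability of the Thurston boundary}\label{sec:thurston}

\standing{In this section $\Gamma=\Mod(S)$, with a finite symmetric generating set $\Sigma$. We write $T=\Teich(S)$ and $P=\PML(S)$. We fix a metric $d$ on Thurston's compactification $\overline T=T\cup P$, and denote the standard action on $\overline T$ by $\rho_0$.}

A \emph{curve} is the isotopy class of an essential, nonperipheral simple closed curve. We need the following classical facts; see \cite{FLP,MP,FM}. The space $\overline T$ is a closed ball with boundary $P$. The action on $P$ is minimal, so curves are dense in $P$. Each pseudo-Anosov class $\varphi$ acts on $P$ with north--south dynamics, and by minimality the attracting points $\varphi^+$ are dense. The intersection numbers $i(\cdot,b)$ with curves $b$ are continuous on $\ML(S)$ and separate its points. Finally, since $3g-3+p\ge2$, any two curves are joined by a chain of curves in which consecutive terms are disjoint.

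\subsection{Rescaling closed leaves}
For each curve $b$, fix a pants decomposition containing $b$. Its Dehn--Thurston coordinates \cite[\S1.2 and Theorem 3.1.1]{PH} give a homeomorphism, commuting with scaling, from $\ML(S)$ to a product of copies of
\[
\{(m,t)\mid m\ge0,\ t\in\mathbb R\}\,/\,(0,t)\sim(0,-t).
\]
There is one factor for each pants curve. In the factor for $b$, the coordinate $m$ is $i(\lambda,b)$, and $t$ measures twisting about $b$. We use two properties.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If $m=0$, then $|t|$ is the weight of $b$ in $\lambda$. Changing $t$ alone changes only this weight.
\item\label{D2} Changing $t$ alone does not change $i(\lambda,b')$ for any curve $b'$ disjoint from or equal to $b$.
\end{enumerate}
For multicurves \ref{D2} holds because $t$ affects only the gluing along $b$. The general case follows by homogeneity and continuity.

For an integer $k\ge2$, define $\chi_k\colon[0,\infty]\to[0,1]$ by
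\[
\chi_k(y)=\begin{cases}0&y\le k,\\ \log y/\log k-1&k\le y\le k^2,\\ 1&y\ge k^2.\end{cases}
\]
For every $C>0$ we have
\begin{equation}\label{eq:slow}
|\chi_k(Cy)-\chi_k(y)|\le|\log C|/\log k.
\end{equation}
Given a real number $a$ with $|a|<\log k$, let $f_{b,a,k}$ act on the factor for $b$ by
\[
(m,t)\longmapsto\bigl(m,\ t\exp(a\,\chi_k(|t|/m))\bigr),
\]
fixing $(0,0)$ and all the other coordinates. By \eqref{eq:slow}, the second coordinate is strictly increasing in $t$. So $f_{b,a,k}$ is a homeomorphism of $\ML(S)$ that commutes with scaling. It depends continuously on $a$, and it is the identity for $a=0$.

Now let $a$ be a finitely supported real function on the set of curves, and order its support arbitrarily. For $\tau\in[0,1]$ and $k$ large, let $G_{k,\tau}$ be the composition, in this order, of the maps $f_{b,\tau a(b),k}$. The factors need not commute, and the pants decompositions were not chosen equivariantly. The next lemma shows that neither matters in the limit.

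\begin{lemma}\label{lem:limit}
Let $k$ run through a sequence tending to infinity. Suppose that $\tau_k\to\tau$, that $\lambda_k\to\lambda$ in $\ML(S)$, and that
\[
\theta_b=\lim\chi_k\bigl(1/i(\lambda_k,b)\bigr)
\]
exists for each closed leaf $b$ of $\lambda$. Then $G_{k,\tau_k}(\lambda_k)$ converges to the measured lamination obtained from $\lambda$ by multiplying the weight of each closed leaf $b$ by $\exp(\tau a(b)\theta_b)$.
\end{lemma}

\begin{proof}
We apply the factors one at a time. Consider the factor for a curve $b$, and let $(m_k,t_k)$ be the coordinates of $\lambda_k$ at $b$.

If $i(\lambda,b)>0$, then $|t_k|/m_k$ is bounded. So the factor fixes $\lambda_k$ for large $k$.

If $i(\lambda,b)=0$, then $m_k\to0$, and $|t_k|$ tends to the weight $w$ of $b$ in $\lambda$. If $w=0$, the new twisting coordinate also tends to $0$, so the limit is unchanged. If $w>0$, then $\chi_k(|t_k|/m_k)\to\theta_b$ by \eqref{eq:slow}. By \ref{D1}, the new limit is $\lambda$ with the weight of $b$ multiplied by $\exp(\tau a(b)\theta_b)$. For either value of $w$, every closed leaf $b'$ of $\lambda$ is disjoint from or equal to $b$. So by \ref{D2} the numbers $i(\lambda_k,b')$ are unchanged.

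In all cases the new sequence converges to a lamination with the same support, and has the same limits $\theta_{b'}$. We may therefore go on to the next factor.
\end{proof}

The following proposition is the source of the instability. It gives homeomorphisms that almost commute with $\Gamma$, and that nevertheless bring two separated points together.

\begin{proposition}[Almost central homeomorphisms]\label{prop:central}
Let $c,c'$ be distinct disjoint curves. Let $u=[wc+c']$ and $v=[w'c+c']$, where $w,w'>0$. There are homeomorphisms $g_n$ of $\overline T$ and points $u_n,v_n\in P$ such that:
\begin{enumerate}
\item\label{itm:commute} $g_n\rho_0g_n^{-1}\to\rho_0$ in $\Hom(\Gamma,\Homeo(\overline T))$;
\item\label{itm:interior} each compact subset of $T$ is fixed pointwise by $g_n$ for large $n$;
\item\label{itm:pinch} $u_n\to u$ and $v_n\to v$, while $d(g_nu_n,g_nv_n)\to0$.
\end{enumerate}
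\end{proposition}

\begin{proof}
Put $A=\log(w'/w)$. For a curve $b$, let $D(b)$ be the least word length of an element taking $c$ to $b$, or $\infty$ if there is none. Fix $n$, and define $G_{k,\tau}$ using the function
\[
a(b)=A\max\{0,\,1-D(b)/n\}.
\]
This function has finite support, $a(c)=A$, and $|a(sb)-a(b)|\le|A|/n$ for all $s\in\Sigma$ and all $b$.

\smallskip
\emph{Almost commuting on $P$.} Let $\omega(\eta)$ be the supremum of $d([\mu],[\mu'])$ over all nonzero $\mu,\mu'\in\ML(S)$ such that
\[
e^{-\eta}i(\mu,b)\le i(\mu',b)\le e^{\eta}i(\mu,b)\qquad\text{for every curve }b.
\]
By compactness of $P$, we have $\omega(\eta)\to0$ as $\eta\to0$. We claim that for all large $k$,
\begin{equation}\label{eq:almost}
d(G_{k,\tau}sx,\ sG_{k,\tau}x)\le\omega(|A|/n)+1/n
\qquad\text{for all }x\in P,\ s\in\Sigma,\ \tau\in[0,1].
\end{equation}
If not, there is a sequence of counterexamples $x=[\lambda_k]$, $\tau=\tau_k$, with $s$ fixed and $k\to\infty$. After rescaling and passing to a subsequence, the hypotheses of Lemma~\ref{lem:limit} hold with $\lambda\ne0$. Since $i(s\lambda_k,sb)=i(\lambda_k,b)$, the lemma also applies to $s\lambda_k$, and the limit attached to the leaf $sb$ is $\theta_b$. So $G_{k,\tau_k}s\lambda_k$ and $sG_{k,\tau_k}\lambda_k$ both converge to reweightings of $s\lambda$. The weight of $sb$ is multiplied by $\exp(\tau a(sb)\theta_b)$ in the first, and by $\exp(\tau a(b)\theta_b)$ in the second. The two limits are thus within $\omega(|A|/n)$ of each other in $P$, a contradiction.

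\smallskip
\emph{The points $u_n$ and $v_n$.} Choose, independently of the maps above, measured laminations $\nu_n\to w'c+c'$ without closed leaves. Choose also $\mu_n\to c'$ without closed leaves and disjoint from $c$. This is possible because $c'$ lies in a component of $S-c$ that is not a pair of pants. Set $u_n=[wc+\mu_n]$ and $v_n=[\nu_n]$.

Apply Lemma~\ref{lem:limit} to constant sequences, recalling that $\chi_k(\infty)=1$. For fixed $n$, as $k\to\infty$, it gives
\[
G_{k,1}u_n\to[w'c+\mu_n],\qquad G_{k,1}v_n\to v_n.
\]
Fix $k=k(n)$ so large that \eqref{eq:almost} holds and both points are within $1/n$ of these limits. Write $G_\tau=G_{k(n),\tau}$. As $n\to\infty$, both $G_1u_n$ and $G_1v_n$ tend to $v$. So \eqref{itm:pinch} holds for any $g_n$ extending $G_1$.

\smallskip
\emph{Extending over the ball.} Fix a collar $P\times[0,1)$ of $P=P\times\{0\}$ in $\overline T$. Given a small $r_0>0$ and a large integer $M$, choose $r_0>r_1>\dots>r_M>0$ so that every $s\in\Sigma$ maps $P\times[0,r_{j+1}]$ into $P\times[0,r_j)$. Let $\sigma$ be the function on $[0,1)$ that equals $j/M$ at $r_j$, is linear between these points, and is constant on $[0,r_M]$ and on $[r_0,1)$. Define
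\[
g_n(x,r)=(G_{\sigma(r)}x,\ r)
\]
on the collar, and let $g_n$ be the identity elsewhere. This is a homeomorphism of $\overline T$ extending $G_1$.

Let $s\in\Sigma$ and $z\in\overline T$. If neither $z$ nor $sz$ lies in $P\times[0,r_0)$, then $g_nsz=sg_nz$. Otherwise we can write $z=(x,r)$ and $sz=(x',r')$. The numbers $r$, $r'$ and $d(x',sx)$ tend to $0$ uniformly as $r_0\to0$. The choice of the $r_j$ gives $|\sigma(r)-\sigma(r')|\le2/M$. The map $(\tau,x)\mapsto G_\tau x$ is uniformly continuous. So for $r_0$ small and $M$ large, $g_nsz$ is within $1/n$ of $G_{\sigma(r)}sx$, and $sg_nz$ is within $1/n$ of $sG_{\sigma(r)}x$. With \eqref{eq:almost}, this gives
\[
\sup_{z\in\overline T}d(g_nsz,\,sg_nz)\le\omega(|A|/n)+3/n.
\]
Substituting $g_n^{-1}z$ for $z$ proves \eqref{itm:commute}. Taking also $r_0<1/n$ gives \eqref{itm:interior}.
\end{proof}

\subsection{Generic limits of conjugates}
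Give $\Homeo(T)$ the compact-open topology. Let $\mc C$ be the closure of
\[
\{(g\rho_0g^{-1},\ g|_T)\mid g\in\Homeo(\overline T)\}
\]
in the Polish space $\Hom(\Gamma,\Homeo(\overline T))\times\Homeo(T)$. We call the pairs displayed above \emph{conjugates}. For each $(\rho,j)\in\mc C$, continuity gives $\rho(\gamma)\circ j=j\circ\rho_0(\gamma)$ on $T$. So $\rho$ is an action on the closed ball that is conjugate to $\rho_0$ on the interior. From now on we leave $j$ out of the notation.

Let $\mc N\subset\mc C$ be the set of those $\rho$ that satisfy the following two conditions for every integer $k\ge1$.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} There is a finite set $F\subset\Gamma$ such that, for every $x\in P$, the open $1/k$--balls about the points of $\rho(F)x$ cover $P$.
\item\label{N2} For each pseudo-Anosov class $\varphi$, there are $m\ge1$ and open sets $V^+,V^-\subset P$, with disjoint closures and diameters less than $1/k$, such that $\rho(\varphi^m)(P-V^-)\subset V^+$.
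\end{enumerate}
For fixed $k$ and $\varphi$ these conditions are open, and they hold for all conjugates. So $\mc N$ is a dense $G_\delta$ subset of $\mc C$, and is itself Polish. By \ref{N1}, each $\rho\in\mc N$ is minimal on $P$.

\begin{lemma}\label{lem:poles}
For each $\rho\in\mc N$ and each pseudo-Anosov class $\varphi$, there are distinct points $\varphi_\rho^+,\varphi_\rho^-\in P$ such that, as $\ell\to\infty$,
\[
\rho(\varphi)^{\pm\ell!}x\to\varphi_\rho^\pm\qquad\text{for all }x\in P-\{\varphi_\rho^\mp\}.
\]
These points depend continuously on $\rho\in\mc N$.
\end{lemma}

\begin{proof}
The inclusion in \ref{N2} still holds if $m$ is replaced by a multiple, and it is equivalent to $\rho(\varphi^{-m})(P-V^+)\subset V^-$. Consider only $k$ so large that two sets of diameter less than $1/k$ cannot cover $P$. Passing to a common multiple of the exponents, we see that any two of the sets $V^+$ in \ref{N2} intersect. The same holds for the sets $V^-$. Their diameters can be made arbitrarily small, so there is a unique point $\varphi_\rho^\pm$ lying in the closures of all the $V^\pm$. The two points are distinct, and the convergence follows. The sets $V^\pm$ that work for $\rho$ also work for all nearby actions, which gives continuity.
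\end{proof}

The lemma characterizes $\varphi_\rho^\pm$. Consequently
\[
(\gamma\varphi\gamma^{-1})_\rho^+=\rho(\gamma)\varphi_\rho^+,\qquad(\varphi^{-1})_\rho^+=\varphi_\rho^-,
\]
and $\varphi_\rho^+=g(\varphi^+)$ when $\rho=g\rho_0g^{-1}$.

Let $\mc R\subset\mc N\times\mc N$ be the set of pairs $(\rho,\rho')$ with the following property. For every $\delta>0$ there is a $k$ such that, for all pseudo-Anosov classes $\varphi$ and $\psi$,
\begin{equation}\label{eq:R}
d(\varphi_\rho^+,\psi_\rho^+)<1/k\ \Longrightarrow\ d(\varphi_{\rho'}^+,\psi_{\rho'}^+)\le\delta.
\end{equation}
By Lemma~\ref{lem:poles}, the set $\mc R$ is Borel.

\begin{lemma}\label{lem:factor}
Let $\rho,\rho'\in\mc N$. If a continuous surjection $h\colon P\to P$ intertwines $\rho$ with $\rho'$ on a finite index subgroup of $\Gamma$, then $(\rho,\rho')\in\mc R$.
\end{lemma}

\begin{proof}
Given $\varphi$, surjectivity lets us choose $x\ne\varphi_\rho^-$ with $h(x)\ne\varphi_{\rho'}^-$. For large $\ell$, the class $\varphi^{\ell!}$ lies in the subgroup. Lemma~\ref{lem:poles} then gives $h(\varphi_\rho^+)=\varphi_{\rho'}^+$. Now \eqref{eq:R} follows from uniform continuity of $h$.
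\end{proof}

\begin{lemma}\label{lem:meager}
For each $\rho'\in\mc N$, the set $\{\rho\in\mc N\mid(\rho,\rho')\in\mc R\}$ is meager in $\mc N$.
\end{lemma}

\begin{proof}
Let $\mc O(\delta,k)$ be the set of $\rho\in\mc N$ for which \eqref{eq:R} fails for some $\varphi$ and $\psi$. This set is open. It is enough to find one $\delta>0$ such that $\mc O(\delta,k)$ is dense for every $k$.

Suppose first that $(\rho_0,\rho')\notin\mc R$. Then there are $\delta>0$ and pseudo-Anosov classes $\varphi_n,\psi_n$ such that
\[
d(\varphi_n^+,\psi_n^+)\to0,\qquad d((\varphi_n)_{\rho'}^+,(\psi_n)_{\rho'}^+)>\delta.
\]
Homeomorphisms of $\overline T$ are uniformly continuous. So every conjugate lies in every $\mc O(\delta,k)$, and these sets are dense.

Suppose instead that $(\rho_0,\rho')\in\mc R$. Then $\varphi^+\mapsto\varphi_{\rho'}^+$ is a well defined, uniformly continuous map on a dense subset of $P$. It extends to a continuous map $\alpha\colon P\to P$. This map is not constant, since $\varphi_{\rho'}^+\ne\varphi_{\rho'}^-$.

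We claim that $\alpha$ is nonconstant on the arc $\{[wc+c']\mid w>0\}$ for some pair of distinct disjoint curves $c,c'$. Otherwise, by continuity, $\alpha$ would take the same value on any two disjoint curves. It would then be constant on the set of all curves, which is dense in $P$. So we can choose $u$ and $v$ on such an arc, and $\delta>0$, with $d(\alpha(u),\alpha(v))>\delta$.

Take $g_n$, $u_n$ and $v_n$ from Proposition~\ref{prop:central}. Each $g_n$ is continuous, so after moving $u_n$ and $v_n$ slightly we may assume that $u_n=\varphi_n^+$ and $v_n=\psi_n^+$ for pseudo-Anosov classes $\varphi_n,\psi_n$. Let $g\in\Homeo(\overline T)$, and let $\rho_n$ be the conjugate defined by $gg_n$. By parts \eqref{itm:commute} and \eqref{itm:interior} of the proposition, $\rho_n$ converges in $\mc N$ to the conjugate defined by $g$. By part \eqref{itm:pinch},
\[
d\bigl((\varphi_n)_{\rho_n}^+,(\psi_n)_{\rho_n}^+\bigr)=d(gg_nu_n,\,gg_nv_n)\to0,
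\]
whereas
\[
d\bigl((\varphi_n)_{\rho'}^+,(\psi_n)_{\rho'}^+\bigr)=d(\alpha(u_n),\alpha(v_n))>\delta
\]
for large $n$. So for each $k$ the sequence $\rho_n$ eventually lies in $\mc O(\delta,k)$. The closure of $\mc O(\delta,k)$ thus contains all conjugates, and hence all of $\mc N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Let $\mc V$ be an open neighborhood of the standard action on $P$. Let $\mc W$ be the set of elements of $\mc N$ whose restriction to $P$ lies in $\mc V$. It is open in $\mc N$ and contains $\rho_0$. Since $\mc R$ contains the diagonal, Lemma~\ref{lem:meager} shows that points of $\mc N$ are meager. So $\mc W$ is a nonempty Polish space without isolated points.

A Borel subset of a product of Polish spaces whose sections in one direction are all meager is itself meager, by the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kec}. Together with Lemma~\ref{lem:meager}, this shows that
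\[
\mc Q=\{(\rho,\rho')\in\mc W\times\mc W\mid(\rho,\rho')\notin\mc R\text{ and }(\rho,\rho_0)\notin\mc R\}
\]
is comeager in $\mc W\times\mc W$. Mycielski's theorem \cite[Theorem 19.1]{Kec} states that a comeager relation on a nonempty perfect Polish space contains all pairs of distinct points of some Cantor set. Let $\mc K'\subset\mc W$ be such a Cantor set for $\mc Q$.

Restriction to $P$ is injective on $\mc K'$, because two elements with the same restriction form a pair in $\mc R$. Its image $\mc K$ is therefore a Cantor set in $\mc V$. The actions in $\mc K$ are minimal by \ref{N1}. Assertion (1) of the theorem follows from Lemma~\ref{lem:factor}, and assertion (2) holds for every element of $\mc C$.
\end{proof}

\end{document}
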